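\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,esint}

\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator*{\esssup}{ess\,sup}
\DeclareMathOperator{\dv}{div}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fm}{\mathfrak{m}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{propo}{Proposition}[section]
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]

\begin{document}

\title{On the continuity of solutions to kinetic equations\\ of $p$-Laplace type with $L^1$ source}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
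We study bounded weak solutions of kinetic equations modelled on
$$\partial_t u+v\cdot\nabla_x u-\dv_v\big(|\nabla_v u|^{p-2}\nabla_v u\big)=f,\qquad x,v\in\R^N,\quad 1<p<\infty.$$
For all $N\geqslant1$ and $p\neq2$, and for coefficients that are measurable in $(t,x)$ and uniformly continuous in $v$, we prove that solutions are continuous under a Wolff potential condition on $f\in L^1$, and H\"older continuous if $f$ is bounded. For coefficients that are measurable in all the variables, we prove that the De Giorgi--Nash--Moser theorem is true if and only if
$$p=2,\qquad\text{or}\qquad N=1\ \text{ and }\ p>2.$$
In every other case we construct a bounded discontinuous solution with $f=0$.
\end{abstract}

\section{Introduction and main results}

Let $\Omega\subset\R^{1+2N}$, $N\geqslant1$, be a bounded open set, with points $z=(t,x,v)$. We write $Y:=\partial_t+v\cdot\nabla_x$, and $\nabla$, $\dv$ act in the variable $v$ unless another one is indicated. This paper concerns the equation
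\begin{equation}\label{eq}
Yu-\dv\ba(z,\nabla u)=f(z),\qquad z\in\Omega,\quad f\in L^1(\Omega),
\end{equation}
where $\ba:\Omega\times\R^N\to\R^N$ is a Carath\'eodory function and, for some $K_1,K_2>0$,
\begin{equation}\label{struct}
\ba(z,\xi)\cdot\xi\geqslant K_1|\xi|^p,\qquad |\ba(z,\xi)|\leqslant K_2|\xi|^{p-1},\qquad 1<p<\infty.
\end{equation}
The principal example is given by a measurable symmetric matrix $A(z)$:
\begin{equation}\label{model}
\ba(z,\xi)=\ba_{A(z)}(\xi),\qquad \ba_A(\xi):=(A\xi\cdot\xi)^{\frac{p-2}{2}}A\xi,\qquad \Lambda^{-1}I\leqslant A\leqslant\Lambda I.
\end{equation}
For $A=I$ this is the kinetic $p$-Laplacian.

When $p=2$ and $A=I$, equation \eqref{eq} goes back to Kolmogorov \cite{Kol}. For linear equations with measurable coefficients, Pascucci and Polidoro \cite{PP} proved local boundedness and Wang and Zhang \cite{WZ} proved H\"older continuity. Golse, Imbert, Mouhot and Vasseur \cite{GIMV} obtained H\"older continuity and the Harnack inequality by De Giorgi's method, and Guerand and Mouhot \cite{GM} gave a quantitative proof. When $u$ and the data do not depend on $x$, \eqref{eq} is a parabolic equation of $p$-Laplace type. For $f=0$ its bounded solutions are H\"older continuous for every $p>1$ and all measurable coefficients, by DiBenedetto's method of intrinsic scaling \cite{DiB}.

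It is natural to ask whether these two theories have a common extension. Garain and Nystr\"om \cite{GN} treated nonlinear kinetic equations with quadratic growth and left the case $p\neq2$ as an open problem. Local boundedness for $p\neq2$ is studied by Dietert, Niebel and Nystr\"om \cite{DNN}. We know of no earlier continuity theorem or counterexample for $p\neq2$, even when $A=I$ and $f=0$. The difficulty is that an oscillation $\delta$ over velocities of size $r$ belongs to the time scale $\delta^{2-p}r^p$ and to the space scale $\delta^{2-p}r^{p+1}$. A change of level therefore distorts a cylinder in $x$ relative to $v$, as it distorts a box in an anisotropic elliptic equation.

For anisotropic elliptic equations with $\sum 1/p_i=1$ and $L^1$ data, Savchenko, Skrypnik and Yevgenieva \cite{SSY} proved continuity by running the iteration of Kilpel\"ainen and Mal\'y \cite{KM} on boxes whose shape is readjusted to every increment of the level. Parabolic versions of that iteration are due to Liskevich, Skrypnik and Sobol \cite{LSS,LS}. We carry the idea of \cite{SSY} over to \eqref{eq} and use it to answer the continuity question.

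To state the results, fix a number $\kappa$ with
\begin{equation}\label{kappa}
\kappa\geqslant0,\qquad 1+\kappa>\max\Big\{N(p-2),\ \frac{2N(2-p)}{p}\Big\}.
\end{equation}
Set $f=0$ outside $\Omega$ and define
\begin{equation}\label{wolff}
\cW_f(\rho):=\sup_{v_0\in\R^N}\int_0^\rho\Big(r^{p-N}\esssup_{(t,x)}\int_{B_r(v_0)}|f(t,x,v)|\,dv\Big)^{\frac1{p-1+\kappa}}\frac{dr}{r}.
\end{equation}

\begin{definition}
A bounded weak solution of \eqref{eq} is a function $u\in L^\infty(\Omega)$ with $\nabla u\in L^p_{\rm loc}(\Omega)$ such that
$$\int_\Omega\big(-u\,Y\varphi+\ba(z,\nabla u)\cdot\nabla\varphi\big)\,dz=\int_\Omega f\varphi\,dz\qquad\text{for all }\varphi\in C_0^1(\Omega).$$
\end{definition}

\begin{theorem}\label{th1}
Let $u$ be a bounded weak solution of \eqref{eq}--\eqref{struct}. Assume one of the following:
\begin{itemize}
\item[\rm(I)] $N\geqslant1$, $p\neq2$, $\ba$ has the form \eqref{model}, and $|A(t,x,v)-A(t,x,v')|\leqslant\fm(|v-v'|)$ for a nondecreasing function $\fm$ with $\fm(0+)=0$;
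\item[\rm(II)] $N=1$ and $p>2$.
\end{itemize}
If $\lim_{\rho\to0}\cW_f(\rho)=0$, then $u\in C(\Omega)$. If $\cW_f(\rho)=O(\rho^\alpha)$ for some $\alpha>0$, in particular if $f$ is bounded, then $u$ is locally H\"older continuous in $\Omega$.
\end{theorem}

\begin{theorem}\label{th2}
Let $p>2$ and $N\geqslant2$, or let $1<p<2$ and $N\geqslant1$. Then there are a measurable matrix $A$ as in \eqref{model} and a bounded weak solution of $Yu=\dv\ba_{A(z)}(\nabla u)$ in a neighbourhood of the origin which has no representative continuous at the origin.
\end{theorem}

\begin{corollary}\label{cor}
Let $N\geqslant1$ and $1<p<\infty$. All bounded weak solutions of all equations \eqref{eq}--\eqref{struct} with $f=0$ are continuous if and only if $p=2$, or $N=1$ and $p>2$. In these cases they are locally H\"older continuous.
\end{corollary}

The case $p=2$ of the corollary is known. By Lemma \ref{matrix} below, $u$ then solves $Yu=\dv(A\nabla u)$ with a measurable, symmetric, uniformly elliptic $A$, and weak solutions of this equation are locally H\"older continuous \cite{GIMV}.

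\begin{remark}
For $\frac{4N}{2N+1}<p<2+\frac1N$ one may take $\kappa=0$, and \eqref{wolff} becomes the Wolff potential $\cW_{1,p}$ in the velocity. The condition on $f$ is then sharp in the following sense: if $u=u(v)$ and $f=f(v)\geqslant0$, its local form is necessary for continuity, by the lower potential estimate in \cite{KM}.
\end{remark}

Let us describe the proof of Theorem \ref{th1}. As in \cite{SSY}, we bound the solution away from its infimum by a Kilpel\"ainen--Mal\'y iteration in which the step $\delta_j$ determines the shape of the $j$-th cylinder. The iteration starts from a level set of small measure. In \cite{SSY} this smallness comes from the scale invariance of the energy, which has no analogue here. We use instead that the resulting estimate survives all limits of rescaled solutions. It shows that the zero set of a nonnegative limit is stable under further limits, and it reduces the theorem to the statement that a limit $0\leqslant h\leqslant1$ cannot touch both $0$ and $1$ at one point. We prove that such a point would force a whole $v$-fibre of such points if $p<2$, and, for a further limit, the whole subspace $\{v=0\}$ if $p>2$. Both configurations are then excluded by letting the shape of the cylinders degenerate.

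Theorem \ref{th1} is proved in Sections 2--4 and Theorem \ref{th2} in Section 5.

\section{Preliminaries}

The data are $N,p,K_1,K_2,\kappa$ and, in case (I), $\Lambda$. In case (II) we put $\fm:=0$. The letters $\gamma$ and $c$ denote positive constants, which depend only on the data unless other quantities have been fixed in the argument. Infima, suprema and oscillations of solutions are essential ones, and $p'=p/(p-1)$. For $r,\delta>0$ put $\tau:=\delta^{2-p}r^p$ and
$$Q^{(\delta)}_r(z_0):=\big\{z:\ -\tau<t-t_0<0,\ \ |x-x_0-(t-t_0)v_0|<\tau r,\ \ |v-v_0|<r\big\}.$$
We call $\tau$ the height of the cylinder. The cylinder $\widetilde Q^{(\delta)}_r(z_0)$ is defined in the same way with $|t-t_0|<\tau$. We omit $\delta=1$ and $z_0=0$ from the notation. Since $|p-2|\leqslant p$,
\begin{equation}\label{nest}
Q^{(\delta')}_{r/2}(z_0)\subset Q^{(\delta)}_r(z_0)\quad\text{and}\quad\widetilde Q^{(\delta')}_{r/2}(z_0)\subset\widetilde Q^{(\delta)}_r(z_0)\qquad\text{if }\ \tfrac12\leqslant\delta'/\delta\leqslant2.
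\end{equation}

We need three auxiliary lemmas. The first is the chain rule.

\begin{lemma}\label{chain}
Let $u$ be bounded, $\nabla u\in L^p_{\rm loc}$ and $Yu=\dv\bb+f$ with $\bb\in L^{p'}_{\rm loc}$, $f\in L^1_{\rm loc}$. If $\Phi'$ is Lipschitz and piecewise $C^1$, then
$$Y\Phi(u)=\dv\big(\Phi'(u)\bb\big)-\Phi''(u)\,\bb\cdot\nabla u+\Phi'(u)f.$$
\end{lemma}

\begin{proof}
Mollification in $(t,x)$ commutes with $Y$, so $Yu_\epsilon=\dv\bb_\epsilon+f_\epsilon$. Test this with $\Phi'(u_\epsilon)\varphi$. Along a sequence $\epsilon\to0$, the functions $\Phi'(u_\epsilon)$ converge boundedly a.e.\ and their gradients converge weakly in $L^p_{\rm loc}$, while $\bb_\epsilon$ and $f_\epsilon$ converge strongly.
\end{proof}

The second lemma takes the place of the Sobolev embedding. The use of Kolmogorov's kernel for this purpose comes from \cite{PP,GM}.

\begin{lemma}\label{kol}
Let $G\in L^\infty$, $S\in L^{p'}$ and $\mu\in L^1$ have bounded supports in $\{t<0\}$. Suppose that $\nabla G\in L^p$ and $YG=\dv S+\mu$ in $\{t<0\}$.
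\begin{itemize}
\item[\rm(i)] There is $\gamma_0=\gamma_0(N)$ such that, if $T,V>0$ and $(TV^2)^N\geqslant\gamma_0\sup_t\|G(t)\|_1$, then
$$|\{G\geqslant1\}|\leqslant\gamma\Big(V^p\|\nabla G\|_p^p+(T/V)^{p'}\|S\|_{p'}^{p'}+T\|\mu\|_1\Big).$$
\item[\rm(ii)] If the supports lie in a fixed bounded set and $\nabla G$, $S$, $\mu$ are bounded in $L^1$, then $G$ lies in a relatively compact subset of $L^1$.
\end{itemize}
\end{lemma}

\begin{proof}
For $a>0$, the semigroup $P_s$ of the equation $Yu=a\Delta_vu$ has the kernel
$$\Gamma(s;x,v;y,w)=\frac{c_N}{(as^2)^N}\exp\Big(-\frac{|v-w|^2}{4as}-\frac{3\,|x-y-s(v+w)/2|^2}{as^3}\Big).$$
Its integral over $(x,v)$, or over $(y,w)$, equals $1$. The corresponding integrals of $|\nabla_w\Gamma|$ are at most $\gamma(as)^{-1/2}$. Hence on every $L^q$ we have $\|P_s\|\leqslant1$ and $\|P_s\dv\|\leqslant\gamma(as)^{-1/2}$. Duhamel's formula gives, for a.e.\ $t<0$,
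$$G(t)=P_TG(t-T)+\int_0^TP_s\big[-a\dv\nabla G+\dv S+\mu\big](t-s)\,ds.$$
For (i) take $a=V^2/T$. The first term is at most $1/4$ if $\gamma_0=4c_N$. The three parts of the integral have space-time norms at most $\gamma V\|\nabla G\|_p$ in $L^p$, $\gamma(T/V)\|S\|_{p'}$ in $L^{p'}$ and $T\|\mu\|_1$ in $L^1$. Chebyshev's inequality gives the claim.

For (ii) take $a=1$ and $T$ so large that the first term vanishes. Split the integral by a smooth cutoff at $s\approx\epsilon$. The part with small $s$ is $O(\sqrt\epsilon)$ in $L^1$. The other part has a smooth kernel, so it is locally bounded in $C^1$.
\end{proof}

\begin{lemma}\label{dens}
If $E\subset\R^{1+2N}$ is measurable, then for a.e.\ $z_0\in E$ the density of $E$ in $Q^{(\delta)}_r(z_0)$ tends to $1$ as $r$ and $\tau$ tend to $0$.
\end{lemma}

\begin{proof}
The mean of $g\geqslant0$ over $Q^{(\delta)}_r(z_0)$ is at most
$$2^N\fint_{B_r(v_0)}\fint_{B_{2\tau r}(x_0)}\fint_0^\tau g(t_0-s,x-sv,v)\,ds\,dx\,dv.$$
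So the maximal operator of these cylinders is dominated by the composition of the Hardy--Littlewood operators in $v$, in $x$ and along the measure preserving flow of $Y$. It is therefore bounded on $L^2$, and the lemma follows by approximation with continuous functions.
\end{proof}

\section{Oscillation Estimates}

Throughout this section (I) or (II) holds. Put
$$\theta(\rho):=\cW_f(\rho)^{\frac{p-1+\kappa}{p-1}}.$$

\begin{propo}\label{prop}
There is $\varepsilon_*\in(0,\frac12)$, depending only on the data, with the following property. Let $u$ be a bounded weak solution in $\widetilde Q^{(\omega)}_\rho(z_0)$ whose oscillation there is at most $\omega$, and let $\fm(2\rho)\leqslant\varepsilon_*$. Then either
$$\omega\leqslant\varepsilon_*^{-1}\theta(\rho)\qquad\text{or}\qquad\osc_{\widetilde Q^{(\omega)}_{\varepsilon_*\rho}(z_0)}u\leqslant(1-\varepsilon_*)\,\omega.$$
\end{propo}

Sections 3.1--3.4 contain the Kilpel\"ainen--Mal\'y iteration and use only \eqref{struct}. Section 3.5 introduces the limits of rescaled solutions, and Section 3.6 gives a comparison lemma for them. Their zero sets are studied in Section 3.7 for $p<2$ and in Section 3.8 for $p>2$. The proposition is deduced in Section 3.9.

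\subsection{Change of Variables}

Write $z_0\circ z:=(t_0+t,\ x_0+x+tv_0,\ v_0+v)$. If $u$ solves \eqref{eq}, then
\begin{equation}\label{scale}
\tilde u(z):=\delta^{-1}u\big(z_0\circ(\tau t,\tau rx,rv)\big),\qquad\tau=\delta^{2-p}r^p,
\end{equation}
solves an equation of the same type with the same data. The cylinder $Q^{(\delta)}_r(z_0)$ becomes $Q_1$, the source is multiplied by $\delta^{1-p}r^p$, and
\begin{equation}\label{scaleW}
\cW_{\tilde f}(\rho)=\delta^{-\frac{p-1}{p-1+\kappa}}\cW_f(r\rho),\qquad\tilde\fm(\rho)=\fm(r\rho).
\end{equation}
The class of equations is also preserved by $u\mapsto k\pm u$ and by the reflection $(x,v)\mapsto(-x,-v)$.

\subsection{Local Energy Estimates}

Let $\Phi$ be as in Lemma \ref{chain} and convex, with $\Phi''>0$ where $\Phi'\neq0$. Let $\zeta\geqslant0$ have compact support, with $\zeta^p$ Lipschitz and $\nabla\zeta$ bounded. Lemma \ref{chain}, conditions \eqref{struct} and Young's inequality give
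\begin{equation}\label{energy}
-\int\Phi(u)\,Y\zeta^p+\frac{K_1}2\int\Phi''(u)|\nabla u|^p\zeta^p\leqslant\gamma\int\frac{|\Phi'(u)|^p}{\Phi''(u)^{p-1}}|\nabla\zeta|^p+\int|\Phi'(u)f|\,\zeta^p,
\end{equation}
where the quotient is zero if $\Phi'(u)=0$. Define
$$\epsilon_0:=\frac{p}{N(p+2)},\qquad s_0:=1+\epsilon_0+\frac{2(p-2)}{p+2},\qquad\sigma:=\max\{1,(1+\lambda)(p-1)\}.$$
The second inequality in \eqref{kappa} is equivalent to $\max\{1,p-1\}-s_0<\epsilon_0\kappa$. So we can fix $\lambda\in(0,1)$ with
\begin{equation}\label{lambda}
\sigma+\lambda-s_0<\epsilon_0\kappa.
\end{equation}

In the next two lemmas $w$ is a bounded weak solution in $Q_1$ with source $g$, and
$$m:=\int_{Q_1\cap\{w>0\}}(1+w)^\sigma+\int_{Q_1}|g|.$$
We fix a smooth $0\leqslant\zeta\leqslant1$ which equals $1$ on $Q_{1/2}$ and vanishes near the bottom and the sides of $Q_1$.

\begin{lemma}\label{en}
We have
$$\sup_{-1<t<0}\int(w-1)_+\zeta^p\,dx\,dv+\int_{Q_1\cap\{w>0\}}\frac{|\nabla w|^p}{(1+w)^{1+\lambda}}\,\zeta^p\leqslant\gamma m.$$
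\end{lemma}

\begin{proof}
Take $\Phi(0)=0$ and $\Phi'(s)=1-(1+s_+)^{-\lambda}$. Then $c(s-1)_+\leqslant\Phi(s)\leqslant s_+$, and the quotient in \eqref{energy} is at most $\gamma(1+w)^{(1+\lambda)(p-1)}$ on $\{w>0\}$. Apply \eqref{energy} with $\zeta^p$ multiplied by Lipschitz approximations of the indicator of $\{t<t_*\}$, for $t_*\in(-1,0)$.
\end{proof}

\subsection{Kilpel\"ainen--Mal\'y Lemma}

\begin{lemma}\label{km}
If $w\leqslant L$ in $Q_1$ and $L\geqslant1$, then
$$\int_{Q_{1/2}\cap\{w>2\}}w^\sigma\leqslant\gamma\,L^{\epsilon_0\kappa}\,m^{1+\epsilon_0}.$$
\end{lemma}

\begin{proof}
We may assume $m>0$. Let $H$ be smooth and nondecreasing, with $H=0$ on $(-\infty,1]$ and $H=1$ on $[2,\infty)$. For $l\geqslant1$ put $G:=\zeta^pH(w/l)$. By Lemma \ref{chain}, $YG=\dv S+\mu$ with
$$S=l^{-1}\zeta^pH'\ba,\qquad\mu=-l^{-2}\zeta^pH''\,\ba\cdot\nabla w-l^{-1}H'\,\ba\cdot\nabla\zeta^p+H\,Y\zeta^p+l^{-1}\zeta^pH'g.$$
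The definition of $m$ and Lemma \ref{en} give
$$|\{w>l\}|\leqslant ml^{-\sigma},\qquad\int_{\{l<w<2l\}}|\nabla w|^p\zeta^p\leqslant\gamma ml^{1+\lambda},\qquad\sup_t\|G(t)\|_1\leqslant\gamma_1m/l.$$
Put $m_l:=ml^{\lambda-1}$. Using H\"older's inequality for the second term of $\mu$, we find
$$\|\nabla G\|_p^p\leqslant\gamma l^{2-p}m_l,\qquad\|S\|_{p'}^{p'}\leqslant\gamma l^{2-p'}m_l,\qquad\|\mu\|_1\leqslant\gamma m_l.$$
Apply Lemma \ref{kol}(i) with $T$ and $V$ determined by $T=l^{2-p}V^p$ and $(TV^2)^N=\gamma_0\gamma_1m/l$. Each of its three terms is at most $\gamma Tm_l$, and $T=\gamma(m/l)^{\epsilon_0}l^{-2(p-2)/(p+2)}$. Therefore
$$|Q_{1/2}\cap\{w>2l\}|\leqslant\gamma\,m^{1+\epsilon_0}\,l^{\lambda-s_0}.$$
Multiply by $(4l)^\sigma$, sum over the values $l=1,2,4,\dots$ not exceeding $L$, and use \eqref{lambda}.
\end{proof}

\subsection{The Sequences $\{k_j\}$ and $\{\delta_j\}$, Lower Bound of $u$}

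\begin{lemma}\label{mass}
There is $\nu\in(0,1)$, depending only on the data, with the following property. If $u\geqslant0$ is a bounded weak solution in $Q_1$ and
$$|Q_1\cap\{u<1\}|\leqslant\nu|Q_1|,\qquad\cW_f(1)\leqslant\nu,$$
then $u\geqslant\frac12$ a.e.\ in $Q_{1/2}$.
\end{lemma}

\begin{proof}
Put $w:=1-u\leqslant1$. Fix $r_0\leqslant\frac12$ so small that $Q^{(\delta)}_{r_0}(z_0)\subset Q_1$ for all $z_0\in Q_{1/2}$ and $\delta\in[\frac1{16},\frac14]$. Let $z_0\in Q_{1/2}$, and let $\nu_0\in(0,\frac12)$ be a constant to be chosen. For $j\geqslant0$ set $r_j:=4^{-j}r_0$ and
$$b_j:=\Big(\frac{r_j^p}{\nu_0}\esssup_{(t,x)}\fint_{B_{r_j}(v_0)}|f|\,dv\Big)^{\frac1{p-1+\kappa}},\qquad\delta_j:=2^{-j-4}+\sum_{i\geqslant0}2^{-|i-j|}b_i,$$
$$k_0:=0,\qquad k_{j+1}:=k_j+2\delta_j,\qquad Q^j:=Q^{(\delta_j)}_{r_j}(z_0).$$
We have $\sum b_j\leqslant\gamma(\nu_0)\,\nu$. If $\nu$ is small in terms of $\nu_0$, then $\sum\delta_j\leqslant\frac14$, and so $k_j\leqslant\frac12$. Also $\frac12\leqslant\delta_{j+1}/\delta_j\leqslant2$. By \eqref{nest}, $Q^{j+1}\subset Q^{(\delta_j)}_{r_j/2}(z_0)$, and $|Q^{j+1}|\geqslant c|Q^j|$. Define
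$$\mathcal A_j:=\frac1{|Q^j|}\int_{Q^j\cap\{w>k_j\}}\Big(1+\frac{w-k_j}{\delta_j}\Big)^\sigma,\qquad\mathcal F_j:=\delta_j^{1-p}r_j^p\fint_{Q^j}|f|.$$
Since $\delta_j\geqslant b_j$, we have $\mathcal F_j\leqslant\nu_0\delta_j^\kappa$. Rescale $Q^j$ to $Q_1$ and apply Lemma \ref{km} to $(w-k_j)/\delta_j$ with $L=1/\delta_j$. This gives
$$\mathcal A_{j+1}\leqslant\gamma\,\delta_j^{-\epsilon_0\kappa}(\mathcal A_j+\mathcal F_j)^{1+\epsilon_0}.$$
Thus $\mathcal A_j\leqslant\nu_0\delta_j^\kappa$ implies $\mathcal A_{j+1}\leqslant\gamma\nu_0^{1+\epsilon_0}\delta_{j+1}^\kappa$. Choose $\nu_0$ with $\gamma\nu_0^{\epsilon_0}\leqslant1$. Since $\mathcal A_0\leqslant\gamma\nu$, we can then choose $\nu$ so that $\mathcal A_0\leqslant\nu_0\delta_0^\kappa$.

By induction, the density of $\{w>\frac12\}$ in every $Q^j$ is at most $\nu_0$. The radii and heights of the $Q^j$ tend to zero, and $z_0\in Q_{1/2}$ was arbitrary. By Lemma \ref{dens}, $Q_{1/2}\cap\{w>\frac12\}$ is a null set.
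\end{proof}

\subsection{Limits of Rescaled Solutions}

A sequence of nonnegative bounded weak solutions $u_n$ with fixed data will be called \emph{admissible} if every compact subset of $\R^{1+2N}$ lies in the domain of $u_n$ for large $n$, and
$$\cW_{f_n}(R)+\fm_n(R)\to0\qquad\text{for every }R>0.$$
In particular $f_n\to0$ in $L^1_{\rm loc}$. No uniform upper bound on $u_n$ is required. For functions with values in $[0,\infty]$, the notation $h_n\to h$ means that $(1+h_n)^{-1}\to(1+h)^{-1}$ in $L^1_{\rm loc}$. Let $\cH$ be the set of all limits $h:\R^{1+2N}\to[0,\infty]$ of admissible sequences. It is invariant under \eqref{scale} and under the reflection.

Let $\phi$ be continuous on $[0,\infty)$, zero on $[k,\infty)$, and $C^1$ on $[0,k]$ with $\phi'<0$. For $s<k$ put
$$\Phi(s):=\int_s^k\phi,\qquad\Theta(s):=\int_s^k|\phi'|^{1/p},\qquad\mathcal R(s):=\frac{\phi(s)^p}{|\phi'(s)|^{p-1}},$$
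and extend these functions by zero to $[k,\infty]$.

\begin{lemma}\label{compact}
Every admissible sequence has a convergent subsequence, and $\cH$ is compact. For $h\in\cH$ and $\zeta$ as in \eqref{energy},
\begin{equation}\label{E}
-\int\Phi(h)\,Y\zeta^p+c\int|\nabla\Theta(h)|^p\zeta^p\leqslant\gamma\int\mathcal R(h)|\nabla\zeta|^p.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{energy} with $\Phi(s)=(k-s)_+^2$, the gradients $\nabla(k-u_n)_+$ are bounded in $L^p_{\rm loc}$ for each $k$. By Lemma \ref{chain} and a time shift, Lemma \ref{kol}(ii) applies to $\zeta^p(k-u_n)_+^2$. Diagonal arguments give both compactness statements. The functions $\Phi,\Theta,\mathcal R$ are bounded and continuous on $[0,\infty]$, so \eqref{E} follows from \eqref{energy} by lower semicontinuity.
\end{proof}

The \emph{zero set} $Z(h)$ is the closed set of points in every neighbourhood of which $\inf h=0$.

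\begin{lemma}\label{zero}
Let $h\in\cH$, $Q=Q^{(k)}_r(z_0)$ and $|Q\cap\{h\leqslant k\}|<\nu|Q|$. Then $h\geqslant k/2$ a.e.\ in $Q^{(k)}_{r/2}(z_0)$. Moreover, $z_0$ has a neighbourhood $U$ such that, if $h_n\to h$ and the sequence $h_n$ is admissible or lies in $\cH$, then $h_n\geqslant k/2$ a.e.\ in $U$ for large $n$.
\end{lemma}

\begin{proof}
The strict inequality persists when $h$ is replaced by $h_n$ with $n$ large. For an admissible sequence, Lemma \ref{mass} and \eqref{scale} give $h_n\geqslant k/2$ in $Q^{(k)}_{r/2}(z_0)$. This proves the first assertion, which in turn gives the same bound for $h_n\in\cH$. Finally, the strict inequality also persists when $z_0$ is replaced by $z_1=z_0\circ(\epsilon,0,0)$ with $\epsilon>0$ small. Take $U=Q^{(k)}_{r/2}(z_1)$.
\end{proof}

If $z_0\notin Z(h)$, the hypothesis of Lemma \ref{zero} holds for some $k$ and $r$. We obtain three properties of zero sets in $\cH$.
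\begin{itemize}
\item[(Z1)] If $z_0\in Z(h)$, then $\{h\leqslant k\}$ has density at least $\nu$ in $Q^{(k)}_r(z_0)$ for all $k,r>0$.
\item[(Z2)] If $h_n\to h$, $z_n\to z$ and $z_n\in Z(h_n)$, then $z\in Z(h)$.
\item[(Z3)] Let $\cK\subset\cH$ and $D\subset\R^{1+2N}$ be compact, with $D\cap Z(h)=\emptyset$ for all $h\in\cK$. Then all $h\in\cK$ have a common positive lower bound on a common neighbourhood of $D$.
\end{itemize}

\subsection{Comparison with Barriers}

In this subsection we assume (I). This is the only place where the continuity of $A$ in $v$ is used. We consider the two choices
$$w=v-w_0,\quad b(t)=1,\qquad\text{or}\qquad w=x-tv-w_0,\quad b(t)=|t|^p,\quad0\notin[t_1,t_2].$$
In both $Yw=0$. Let $O\subset\R^N$ be bounded and open. A Lipschitz function $\psi(t,w)$ on $[t_1,t_2]\times\overline O$ is a \emph{barrier} if, for a.e.\ $t$ and every constant matrix $A$ as in \eqref{model},
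$$\psi_t\leqslant b(t)\dv_w\ba_A(\nabla_w\psi)\qquad\text{weakly in }O.$$
Where $\psi$ is smooth and $\nabla_w\psi\ne0$, we have
\begin{equation}\label{nondiv}
\dv_w\ba_A(\nabla_w\psi)=|\nabla_w\psi|^{p-2}\operatorname{tr}(\tilde AD_w^2\psi)\qquad\text{with }\ cI\leqslant\tilde A\leqslant\gamma I.
\end{equation}

\begin{lemma}\label{comp}
Let $h\in\cH$ and let $\psi$ be a barrier. Let $\chi(t,x)\geqslant0$ be Lipschitz with bounded support in $[t_1,t_2]\times\R^N$. Assume that $Y\chi\leqslant0$ in
$$D:=\{z:\ t_1<t<t_2,\ w\in O,\ \chi>0\}.$$
If $h\geqslant\psi$ a.e.\ in the parts of $D$ where $t$ is close to $t_1$ or $w$ is close to $\partial O$, then $h\geqslant\psi$ a.e.\ in $D$.
\end{lemma}

\begin{proof}
Let $u_n\to h$ be admissible, and put $A_n^0:=A_n(t,x,0)$. As a function of $z$, the barrier satisfies $Y\psi\leqslant\dv\ba_{A_n^0}(\nabla\psi)$, because $A_n^0$ does not depend on $v$.

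Put $G_n:=(\psi-u_n)_+$ and $\varphi:=\chi\,\eta(w)\,\vartheta(t)\geqslant0$. Here $\eta\in C_0^\infty(O)$ equals $1$ except close to $\partial O$, and $\vartheta(t)=t_2-t$ except close to $t_1$, where it is cut off to zero. Lemma \ref{chain} gives
$$-\frac12\int G_n^2\,Y\varphi\leqslant-\int\big(\ba_{A_n^0}(\nabla\psi)-\ba_{A_n}(\nabla u_n)\big)\cdot\nabla(G_n\varphi)+\int|f_n|G_n\varphi.$$
On $\{G_n>0\}\cap D$ the gradients $\nabla u_n$ are bounded in $L^p$. Since $\fm_n\to0$, replacing $A_n^0$ by $A_n$ changes the right side by $o(1)$. After this replacement the term containing $\nabla G_n$ is nonpositive, by the monotonicity of $\ba_{A_n}$. The term containing $\nabla\varphi$ tends to zero, because $G_n\to0$ in $L^p$ where $\nabla\varphi\neq0$. In the limit we get $\int(\psi-h)_+^2\chi\eta\leqslant0$.
\end{proof}

\subsection{The Singular Case}

\begin{lemma}\label{sing}
Let $p<2$. If $h\in\cH$ and $1-h\in\cH$, then $0\notin Z(h)\cap Z(1-h)$.
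\end{lemma}

\begin{proof}
\emph{Step 1: a barrier.} Let $t_1<0$, $R>2\rho>0$ and $O=\{\rho<|w|<2R\}$. Put
$$\psi:=\varepsilon\big(|w|^{-q}-\vartheta(t)\big),$$
where $\vartheta$ decreases linearly from $2\rho^{-q}$ at $t_1$ to $R^{-q}$ at $t_1/2$, and is constant afterwards. By \eqref{nondiv}, for large $q$ we have $\dv_w\ba_A(\nabla_w\psi)\geqslant c\,\varepsilon^{p-1}$ in $O$. Since $p<2$, $\psi$ is a barrier for all small $\varepsilon$. It is negative near $t=t_1$ and near $|w|=2R$.

Lemma \ref{comp} therefore has the following consequence. If $g\in\cH$ satisfies $g\geqslant k>0$ on $\{t_1<t<t_2,\ |w|<2\rho,\ \chi>0\}$, then
\begin{equation}\label{spread}
g\geqslant k'>0\quad\text{on }\{t_1/2<t<t_2,\ |w|<R/2,\ \chi>0\},
\end{equation}
where $k'$ does not depend on $\chi$ or $t_2$.

\emph{Step 2: zero sets consist of fibres.} Let $g\in\cH$ and $(0,0,v_0)\notin Z(g)$. Then $g$ has a positive lower bound on $\{|t|,|x|,|v-v_0|<2\rho\}$ for some $\rho$. Use \eqref{spread} with $w=v-v_0$, $R>2|v_0|+2\rho$, $t_2=-t_1$ small and
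$$\chi=\big(\rho-|x|-(|v_0|+2R)(t-t_1)\big)_+.$$
It gives $0\notin Z(g)$.

Suppose from now on that $0\in Z(h)\cap Z(1-h)$. By what we have just shown, both zero sets contain the fibre $F:=\{(0,0,v):v\in\R^N\}$.

\emph{Step 3: short cylinders.} Put $h_\tau(z):=h(\tau t,\tau x,v)$, and let $\bar h$ be a weak-$*$ limit along a sequence $\tau\to0$. Use \eqref{E} with $\phi(s)=(1-s/k)_+$ and $k>1$. On $[0,1]$ we have $\Phi(s)=k/2-s+s^2/(2k)$, so after rescaling
$$\int\Big(h_\tau-\frac{h_\tau^2}{2k}\Big)Y\zeta^p\leqslant\gamma\,\tau k^{p-1}\int|\nabla\zeta|^p.$$
Let $\tau\to0$ and then $k\to\infty$. We get $\int\bar h\,Y\zeta^p\leqslant0$, and the same holds for $1-\bar h$. Every test function is a difference of two functions of the form $\zeta^p$. Hence $Y\bar h=0$, that is, $\bar h$ is a function of $(x-tv,v)$.

After exchanging $h$ and $1-h$ if necessary, there is a bounded set $E\subset\R^{2N}$ of positive measure such that $\bar h>0$ where $(x-tv,v)\in E$. Along a subsequence, $\tau^{-1/(2-p)}h_\tau\to g\in\cH$, and $F\subset Z(g)$ by (Z2). On $\{g<\infty\}$ we have $h_\tau\to0$ locally in measure, and so $\bar h=0$ there. Thus $g=\infty$ a.e.\ where $(x-tv,v)\in E$.

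\emph{Step 4: narrow cylinders.} Put $E_v:=\{X:(X,v)\in E\}$. Choose a Lebesgue point $v_0$ of the map $v\mapsto\mathbf 1_{E_v}\in L^1(\R^N)$ with $|E_{v_0}|>0$. Rescale $g$ by \eqref{scale} with $z_0=(0,0,v_0)$ and $\tau r=1$. The rescaled function is infinite a.e.\ where $x-tv\in E_{v_0+rv}$. A limit as $r\to0$ is a function $\tilde g\in\cH$ with
$$0\in Z(\tilde g),\qquad\tilde g=\infty\ \text{ a.e.\ on }\{x-tv\in E_{v_0}\}.$$
Choose $w_0$ and $\epsilon>0$ with $|B_{2\epsilon}(w_0)\setminus E_{v_0}|<\nu|B_\epsilon|$. Define $r$ and $k$ by $\tau=k^{2-p}r^p=2^{p+1}$ and $\tau r=\epsilon$. For every $v_1$, the points of $Q^{(k)}_r(0,w_0,v_1)$ satisfy $|x-tv-w_0|<2\epsilon$. So $\{\tilde g<\infty\}$ has density less than $\nu$ in each of these cylinders. By Lemma \ref{zero},
$$\tilde g\geqslant k/2\quad\text{a.e.\ on }\{-2<t<0,\ |x-tv-w_0|<r\}.$$
Now use \eqref{spread} with $w=x-tv-w_0$, $\rho=r/2$, $R>2|w_0|+r$, $t_1=-1$, $t_2<0$ and
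$$\chi=\Big(L-\frac{|x-w_0|+2R}{|t|}\Big)_+.$$
We have $Y\chi\leqslant0$ for $|w|<2R$, because
\begin{equation}\label{Yy}
Y\,\frac{x-w_0}{t}=-\frac{w}{t^2}.
\end{equation}
Let $L\to\infty$ and $t_2\to0$. Then $\tilde g\geqslant k'$ on $\{-\frac12<t<0,\ |w|<R/2\}$. This set contains all sufficiently small backward cylinders with vertex $0$, which contradicts (Z1).
\end{proof}

\subsection{The Degenerate Case}

In this subsection $p>2$. We write $\ell_x:=\R\times\{x\}\times\{0\}$. We first show that positivity is carried forward along characteristics.

\begin{lemma}\label{char}
If $h\in\cH$, $z_0\notin Z(h)$ and $T>0$, then $z_0\circ(T,0,0)\notin Z(h)$.
\end{lemma}

\begin{proof}
We may assume $z_0=0$. Put $D_\rho:=\{0<t<2T,\ |x-tv|<\rho,\ |v|<\rho\}$. Use \eqref{E} with $\phi(s)=(k-s)_+$ and $\zeta^p=\vartheta(t)\,\eta(x-tv,v)^p$. Here $\eta$ is a cutoff between $B_{\rho/2}\times B_{\rho/2}$ and $B_\rho\times B_\rho$, and $\vartheta$ equals $(2T-t)_+$ for $t\geqslant0$ and vanishes for $t\leqslant-\rho$. If $k$ and $\rho$ are small, then $h\geqslant k$ on the part of the support of $\zeta$ where $t<0$. Hence
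$$|D_{\rho/2}\cap\{h\leqslant k/2\}|\leqslant\gamma(\rho,T)\,k^{p-2}\,|D_\rho\cap\{h\leqslant k\}|.$$
Iterate this $n$ times, where $n(p-2)>2+4N$. For some $\rho'>0$ we obtain $|D_{\rho'}\cap\{h\leqslant k\}|=o(k^{2+4N})$ as $k\to0$. The cylinder $Q^{(k)}_k(T,0,0)$ has measure $ck^{2+4N}$ and lies in $D_{\rho'}$ for small $k$. The claim follows from (Z1).
\end{proof}

Consider a group of transformations \eqref{scale} which contains the time translations and maps each line $\ell_x$ to itself. By Zorn's lemma, every nonempty compact invariant subset of $\cH$ contains a minimal one.

\begin{lemma}\label{minimal}
Let $\cK$ be such a minimal set. There is a closed set $S\subset\R^N$ such that:
\begin{itemize}
\item[\rm(i)] if $x\in S$, then $\ell_x\subset Z(h)$ for all $h\in\cK$;
\item[\rm(ii)] if $x\notin S$, there is $\epsilon>0$ such that $h\geqslant\epsilon$ a.e.\ on $\R\times B_\epsilon(x)\times B_\epsilon$ for all $h\in\cK$.
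\end{itemize}
\end{lemma}

\begin{proof}
Let $S$ be the set of $x$ such that $(0,x,0)\in Z(h)$ for some $h\in\cK$. It is closed by (Z2), and (ii) follows from (Z3) and time translation.

If $(0,x,0)\in Z(h)$, then $(t,x,0)\in Z(h)$ for all $t<0$, by Lemma \ref{char}. So a limit of time translates of $h$ has all of $\ell_x$ in its zero set. The set $\{g\in\cK:\ell_x\subset Z(g)\}$ is therefore nonempty. It is also closed and invariant, and hence equals $\cK$.
\end{proof}

The next lemma is the step that fails for measurable coefficients when $N\geqslant2$. In case (I) we use a barrier of Barenblatt type, as in \cite{DiB}. In case (II) we adapt the logarithmic change of time of DiBenedetto, Gianazza and Vespri \cite{DGV}, with $x$ in the role of time.

\begin{lemma}\label{tube}
If $h\in\cH$ and $h\geqslant\epsilon>0$ a.e.\ on $\R\times B_{2\epsilon}(x_0)\times B_{2\epsilon}$, then $\ell_0\not\subset Z(h)$.
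\end{lemma}

\begin{proof}[Proof in case \rm(I)]
Put $w=x-tv-x_0$, $R=|x_0|+\epsilon$, $O=B_{2R}$ and $\chi=(2R-|x-x_0|)_+/t$. By \eqref{Yy}, $Y\chi\leqslant0$ for $t>0$ and $w\in O$. Let $t_1=(2R+\epsilon)/\epsilon$. At $t=t_1$, the conditions $\chi>0$ and $|w|\leqslant\epsilon$ imply $|v|\leqslant\epsilon$. By Lemma \ref{char}, $h$ has a positive lower bound near the compact set $\{t=t_1,\ |w|\leqslant\epsilon,\ |v|\leqslant\epsilon\}$.

Let $q=\frac{p-1}{p-2}$ and $G(y)=(1-|y|^2)_+$. The flux $\ba_A(\nabla_yG^q)$ is Lipschitz. By \eqref{nondiv} and the inequality $|y|^p\geqslant1-pG/2$,
$$\dv_y\ba_A(\nabla_yG^q)\geqslant c|y|^pG^{q-1}-\gamma G^q\geqslant c_1G^{q-1}-c_2G^q.$$
Hence $\psi=\alpha(t)\,G(w/\rho(t))^q$ is a barrier if
$$\frac{\alpha'}{\alpha}=-\frac{c_2t^p}{M},\qquad\frac{\rho'}{\rho}=\frac{c_1t^p}{2qM},\qquad M:=\alpha^{2-p}\rho^p.$$
These equations make $M'$ a positive constant times $t^p$. So they have a solution for all $t\geqslant t_1$, and $\rho(t)\to\infty$. Take $\rho(t_1)=\epsilon/2$ and $\alpha(t_1)>0$ small, and define $t_2$ by $\rho(t_2)=R$. Lemma \ref{comp} gives $(t,0,0)\notin Z(h)$ for $t$ slightly less than $t_2$.
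\end{proof}

\begin{proof}[Proof in case \rm(II)]
Suppose that $\ell_0\subset Z(h)$.

\emph{Step 1: reduction.} The transformations
\begin{equation}\label{fixx}
g\mapsto r^{-\frac{p+1}{p-2}}\,g(t/r,x,rv),\qquad r>0,
\end{equation}
are of the form \eqref{scale}. Consider the set of $g\in\cH$ such that $\ell_0\subset Z(g)$ and $g=\infty$ a.e.\ on $\{|x-x_0|<\epsilon\}$. It is compact and invariant under \eqref{fixx} and time translations. It is nonempty, since it contains the limits of the transforms of $h$ as $r\to0$.

Take $g$ in a minimal subset, and let $S$ be given by Lemma \ref{minimal}. Then $\emptyset\neq S\neq\R$. Applying (ii) to the transforms \eqref{fixx} with $r\to\infty$, we obtain
\begin{equation}\label{dich}
g=\infty\ \text{ a.e.\ on }\{x\notin S\},\qquad\ell_x\subset Z(g)\ \text{ for }x\in S.
\end{equation}
After a translation in $x$ and possibly a reflection, we may assume that $0\in S$ and that $S$ does not meet some interval $(-\epsilon',0)$.

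\emph{Step 2: the values at $v=0$ and $v=1$.} As $N=1$, the truncations of $g(t,x,\cdot)$ are continuous for a.e.\ $(t,x)$. We claim that
\begin{equation}\label{trace}
g(t,x,0)=0\qquad\text{for a.e.\ }(t,x)\in\R\times S.
\end{equation}
Otherwise $g>k$ on $E\times(-\rho,\rho)$, for some $k,\rho>0$ and some $E\subset\R\times S$ of positive measure. Let $(t_0,x_1)\in E$ be a density point of $E$ with respect to rectangles. Then (Z1) fails at $(t_0,x_1,0)$ for small $r$, contrary to \eqref{dich}.

Next put $k_j:=2^{j/(p-2)}$. For $j\geqslant j_0$, the functions $k_j^{-1}g(2^{-j}t,2^{-j}x,v)$ belong to the compact set of elements of $\cH$ that are infinite a.e.\ on $\{-1<x<0\}$. By Lemma \ref{char}, the zero sets of these elements do not meet $\{x\geqslant0,\ v>0\}$. By (Z3) and time translation, there is $k>0$ such that
\begin{equation}\label{v1}
g\geqslant k\,k_j\quad\text{a.e.\ on }\R\times(0,2^{1-j})\times(1,2),\qquad j\geqslant j_0.
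\end{equation}

\emph{Step 3: there is no flux through $v=0$.} Let $q=(p-1)^2/p>p-2$. By \eqref{E}, the integral of $|\nabla g|^p$ over the intersection of $\{g<s\}$ with a fixed compact set is $O(s^2)$ for $s\leqslant1$. Summing over dyadic $s$ shows that $\nabla\min\{g,1\}^{q/p}\in L^p_{\rm loc}$. By \eqref{trace} and Hardy's inequality,
\begin{equation}\label{hardy}
\mathbf 1_S(x)\,\min\{g,1\}^q\,|v|^{-p}\in L^1_{\rm loc}.
\end{equation}
For $\eta\in(0,1)$ take
$$\phi(s)=\big(\varrho(s)^{1-p}-\varrho(k)^{1-p}\big)_+,\qquad\varrho(s):=\eta+\eta^{1-1/p}s^{1/p}+s.$$
Although $\phi'(0+)=-\infty$, inequality \eqref{E} holds for this $\phi$ and its rescalings, by approximation with $\phi(\cdot+\delta)$. Since $\varrho'\geqslant1$ and $\varrho(s)\leqslant2(\eta+s)$,
$$\mathcal R(s)\leqslant\varrho'(s)^{1-p}\leqslant\min\{1,\gamma(\eta)s^q\},\qquad\Theta(0)\geqslant\tfrac12\log(1+k/\eta).$$
Multiply $\zeta$ in \eqref{E} by a cutoff that is $0$ for $v\leqslant\delta$ and $1$ for $v\geqslant2\delta$. By \eqref{dich} and \eqref{hardy}, the additional term on the right tends to zero with $\delta$. Thus \eqref{E} holds for $g$ with all integrals restricted to $\{v>0\}$. The same is true when $\phi$ is replaced by $\phi_j(s):=k_j^{-1}\phi(s/k_j)$.

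\emph{Step 4: summation over scales.} Let $0\leqslant\zeta_1\leqslant1$ be a Lipschitz function of $v$, equal to $1$ on $[0,1]$ and supported in $[-1,2]$. Let $\vartheta\geqslant0$ be a test function of $t$ with integral $1$, and put $\vartheta_n(t)=n^{-1}\vartheta(t/n)$. Define
$$y_j(x):=\int_\R\int_0^2v\,\Phi(g/k_j)\,\zeta_1^p\,\vartheta_n\,dv\,dt,\qquad0\leqslant y_j\leqslant y_{j+1}\leqslant2\Phi(0).$$
For a.e.\ $t$ and a.e.\ $x\in S\cap(0,2^{1-j})$, the function $\Theta(g/k_j)$ equals $\Theta(0)$ at $v=0$ and $0$ at $v=1$, by \eqref{trace} and \eqref{v1}. Since $k_j^{p-2}=2^j$, Step 3 applied to $\phi_j$ gives
$$y_j'\leqslant2^j\big(\gamma-c\,\Theta(0)^p\,\mathbf 1_S\big)+\gamma\,\Phi(0)/n\qquad\text{in }\mathcal D'(0,2^{1-j}),$$
where $c$ and $\gamma$ do not depend on $\eta$, $j$, $n$. Take right-continuous representatives and integrate over $I_j:=(2^{-j-1},2^{-j}]$. The left side is at least $y_j(2^{-j})-y_{j+1}(2^{-j-1})$, so the sum over $j$ telescopes. With $d_j:=2^j|S\cap I_j|$ we get
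$$c\,\Theta(0)^p\sum_{j=j_0}^{j_0+n-1}d_j\leqslant\gamma n+\gamma\,\Phi(0).$$
Divide by $n$, let $n\to\infty$, and then let $\eta\to0$. The arithmetic means of the bounded sequence $d_j$ tend to zero. Hence so do those of
$$\sum_{i\geqslant0}2^{-i}d_{j+i}=2^j|S\cap(0,2^{-j})|.$$
But \eqref{dich} and (Z1), applied to $Q^{(k_j)}_1$, give $2^j|S\cap(0,2^{-j})|\geqslant2\nu$ for all large $j$. This is a contradiction.
\end{proof}

\begin{lemma}\label{deg}
Let $p>2$. If $h\in\cH$ and $1-h\in\cH$, then $0\notin Z(h)\cap Z(1-h)$.
\end{lemma}

\begin{proof}
Suppose the contrary. By Lemma \ref{char}, time translation and (Z2), the compact set
$$\{g\in\cH:\ 1-g\in\cH,\ \ \ell_0\subset Z(g)\cap Z(1-g)\}$$
is nonempty. Let $\cK$ be a minimal subset for the time translations. Then $\{1-g:g\in\cK\}$ is minimal too. By Lemma \ref{tube}, alternative (ii) of Lemma \ref{minimal} cannot occur for either set. So any $g\in\cK$ satisfies
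$$\{v=0\}\subset Z(g)\cap Z(1-g).$$
By (Z1), the set $\{g\geqslant\frac12\}$ has density at least $\nu$ in $Q^{(1/2)}_1(t,x,0)$ for all $(t,x)$.

Let $\tilde g\in\cH$ be a limit of $\tau^{1/(p-2)}g(\tau t,\tau x,v)$ as $\tau\to\infty$. Then $0\in Z(\tilde g)$. Under this rescaling the $(t,x)$-sections of the above cylinders shrink to points. Integrating over their vertices, we find
$$|(D\times B_1)\cap\{\tilde g=\infty\}|\geqslant\nu|D|\,|B_1|\qquad\text{for every ball }D\subset\R^{1+N}.$$
Hence $|\{v\in B_1:\tilde g(t,x,v)=\infty\}|\geqslant\nu|B_1|$ for a.e.\ $(t,x)$.

Now use \eqref{E} with $\phi(s)=((1+s)^{1-p}-(1+k)^{1-p})_+$. For this choice $\Phi\leqslant1/(p-2)$ and $\mathcal R\leqslant1$. The Poincar\'e inequality in $B_1$ gives
$$\int_{Q_1}\Big(\log\frac{1+k}{1+\tilde g}\Big)_+^p\leqslant\gamma\qquad\text{for all }k>0.$$
Thus $\tilde g=\infty$ a.e.\ in $Q_1$, which contradicts (Z1).
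\end{proof}

\subsection{Proof of Proposition \ref{prop}}

Suppose that the proposition fails with $\varepsilon_*=n^{-2}$ for every $n\geqslant2$. Subtract from the corresponding solution its infimum, and apply \eqref{scale} with $\delta=\omega$ and $r=\rho/n$. By \eqref{scaleW} we obtain solutions $0\leqslant u_n\leqslant1$ in $\widetilde Q_n$ with
$$\cW_{f_n}(n)+\fm_n(2n)\to0,\qquad\osc_{\widetilde Q_{1/n}}u_n>1-n^{-2}.$$
Both $u_n$ and $1-u_n$ are admissible. Along a subsequence $u_n\to h$, where $h,1-h\in\cH$. By Lemma \ref{sing} or Lemma \ref{deg}, the origin lies outside $Z(h)$ or outside $Z(1-h)$. By Lemma \ref{zero}, for large $n$ one of $u_n$ and $1-u_n$ is bounded below by a fixed positive number in a fixed neighbourhood of the origin. This contradicts the lower bound on the oscillation. \qed

\section{Continuity of Solutions, Proof of Theorem \ref{th1}}

Let $z_0$ range over a compact subset of $\Omega$, and put $\omega_0:=2\|u\|_\infty+1$. Choose $\rho_0>0$, independent of $z_0$, such that
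$$\widetilde Q^{(\omega_0)}_{\rho_0}(z_0)\subset\Omega,\qquad\fm(2\rho_0)\leqslant\varepsilon_*,\qquad\theta(\rho_0)\leqslant\varepsilon_*\omega_0.$$
Define
$$\rho_n:=(\varepsilon_*/2)^n\rho_0,\qquad\omega_{n+1}:=\max\big\{(1-\varepsilon_*)\omega_n,\ \varepsilon_*^{-1}\theta(\rho_n)\big\}.$$
Since $\theta$ is nondecreasing, $\theta(\rho_n)\leqslant\varepsilon_*\omega_n$ and $\frac12\omega_n\leqslant\omega_{n+1}\leqslant\omega_n$ for all $n$. By \eqref{nest}, $\widetilde Q^{(\omega_{n+1})}_{\rho_{n+1}}(z_0)\subset\widetilde Q^{(\omega_n)}_{\varepsilon_*\rho_n}(z_0)$. Proposition \ref{prop} and induction give
$$\osc_{\widetilde Q^{(\omega_n)}_{\rho_n}(z_0)}u\leqslant\omega_n\leqslant(1-\varepsilon_*)^n\omega_0+\varepsilon_*^{-1}\sum_{i=0}^{n-1}(1-\varepsilon_*)^{n-1-i}\theta(\rho_i).$$
The right side tends to zero because $\theta(0+)=0$. It does so geometrically if $\cW_f(\rho)=O(\rho^\alpha)$. As $2^{-n}\omega_0\leqslant\omega_n\leqslant\omega_0$, the $n$-th cylinder contains the Euclidean ball with centre $z_0$ and radius $c^{n+1}$, where $c\in(0,1)$ does not depend on $n$ or $z_0$. Both assertions of the theorem follow. \qed

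\section{Discontinuous Solutions, Proof of Theorem \ref{th2}}

We construct a function and its flux first, and the matrix afterwards. This device is familiar from counterexamples for elliptic systems \cite{Sou}. The relation $F\asymp G$ means $cG\leqslant F\leqslant\gamma G$.

\begin{lemma}\label{matrix}
Let $\bb$ be measurable, with $\bb\cdot\nabla u\geqslant c|\nabla u|^p$ and $|\bb|\leqslant\gamma|\nabla u|^{p-1}$. Then $\bb=\ba_{A(z)}(\nabla u)$ for a measurable $A$ as in \eqref{model}.
\end{lemma}

\begin{proof}
Let $\xi=\nabla u$. Where $\xi=0$ put $A=I$. Elsewhere put
$$\mathbf e:=(\bb\cdot\xi)^{\frac{2-p}{p}}\bb,\qquad A:=I-\frac{\xi\otimes\xi}{|\xi|^2}+\frac{\mathbf e\otimes\mathbf e}{\mathbf e\cdot\xi}.$$
Then $A\xi=\mathbf e$, which gives $\ba_A(\xi)=\bb$. The matrix $A$ is positive definite and depends continuously on $(\xi,\mathbf e)/|\xi|$. This pair stays in a compact subset of $\{\mathbf e\cdot\xi>0\}$, so the bounds on $A$ are uniform.
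\end{proof}

It is therefore enough to find a bounded discontinuous $u$ with $\nabla u\in L^p_{\rm loc}$ and $Yu=\dv\bb$, where $\bb$ is as in the lemma. Variables on which $u$ does not depend can be added, with zero flux in the new directions. So we may take $N=2$ if $p>2$ and $N=1$ if $p<2$.

\subsection{The Case $p>2$}

We construct a stationary solution. The main step is to find a bounded function $F$ on $\R^2$ and a field $\bb$ with
\begin{equation}\label{profile}
\dv\bb=-v_1\,v\cdot\nabla F,\qquad\bb\cdot\nabla F\geqslant c|\nabla F|^p,\qquad|\bb|\leqslant\gamma|\nabla F|^{p-1}.
\end{equation}
Let $(r,\theta)$ be polar coordinates and $\mu:=\frac{p+1}{p-2}$. Choose a smooth $B>0$ on $(0,\infty)$ which equals $r^\mu$ near $0$, equals a constant $B_\infty$ for large $r$, and satisfies $\int_0^\infty r^3B'\,dr=0$. To obtain one, start from a nondecreasing function and add a suitable multiple of a bump $\beta\geqslant0$, using $\int r^3\beta'=-3\int r^2\beta$. Put
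$$J(r):=\int_0^rs^3B'(s)\,ds,\qquad E(r):=\frac{B(r)}r,\qquad\varpi(r):=r^{\mu-1}(1+r)^{-\mu-p-1}.$$
The function $J$ vanishes for large $r$, and $(\mu-1)(p-1)=\mu+2$. Comparing powers at $0$ and at $\infty$, we find
\begin{equation}\label{powers}
\varpi\leqslant\gamma E,\qquad r^3\varpi\asymp E^{p-1},\qquad\frac{|J|}r\leqslant\gamma E^{p-1},\qquad r^3B-J=3\int_0^rs^2B\,ds\asymp r^3B.
\end{equation}
Define the $C^1$ function $\Sigma(\theta)$ by $\Sigma(\pi/2)=0$ and $\Sigma'=-|\sin\theta|^{p'-2}\sin\theta$. Then
$$\Sigma(\theta+\pi)=-\Sigma(\theta),\qquad\chi(\theta):=|\sin\theta|^{p'}=-\Sigma'\sin\theta=|\Sigma'|^p.$$
Set
$$F:=-K\int_r^\infty\varpi(s)\,ds+B(r)\,\Sigma(\theta),$$
with $K$ so large that $|B'\Sigma|\leqslant K\varpi/2$. Then $F$ is bounded and Lipschitz, $F(0)<0$, and
$$F_r\asymp\varpi,\qquad|\nabla F|^p\asymp\varpi^p+E^p\chi.$$
Consider the fields
$$\bb^0:=-\frac Jr\,\chi\,e_r-r^3F_r\sin\theta\;e_\theta,\qquad\bb^1:=\varpi^{p-1}\cos2\theta\;e_r-\tfrac12(r\varpi^{p-1})'\sin2\theta\;e_\theta.$$
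They are continuous and vanish at the origin. We have $\dv\bb^1=0$ and
$$r\dv\bb^0=-J'\chi-r^3F_r\cos\theta-r^3B'\Sigma'\sin\theta=-r^3F_r\cos\theta,$$
that is, $\dv\bb^0=-v_1\,v\cdot\nabla F$. By \eqref{powers},
$$\bb^0\cdot\nabla F=F_r\,\chi\,\frac{r^3B-J}{r}\asymp E^p\chi,\qquad|\bb^0|\leqslant\gamma E^{p-1}|\sin\theta|\leqslant\gamma|\nabla F|^{p-1}.$$
Also $|\bb^1|\leqslant\gamma\varpi^{p-1}$. Since $\sin^2\theta\leqslant\chi$,
$$\bb^1\cdot\nabla F\geqslant\varpi^{p-1}F_r(1-2\sin^2\theta)-\gamma\varpi^{p-1}E\chi\geqslant c\,\varpi^p-\gamma E^p\chi.$$
So $\bb:=\bb^0+\epsilon\bb^1$ satisfies \eqref{profile} for small $\epsilon>0$.

For $x_1>0$ define
$$u(x_1,v):=F\big(x_1^{-\frac1{p+1}}v\big),\qquad\tilde\bb(x_1,v):=\frac1{p+1}\,x_1^{-\frac{p-1}{p+1}}\,\bb\big(x_1^{-\frac1{p+1}}v\big).$$
For $x_1<0$ put $u(x_1,v):=-u(-x_1,-v)$ and $\tilde\bb(x_1,v):=\tilde\bb(-x_1,-v)$. By \eqref{profile}, $v_1u_{x_1}=\dv\tilde\bb$ for $x_1\neq0$, and $\tilde\bb$ satisfies the hypotheses of Lemma \ref{matrix}. Moreover $|\nabla u|\leqslant\gamma|x_1|^{-1/(p+1)}\in L^p_{\rm loc}$.

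For $v\neq0$, the limits of $u$ as $x_1\to0\pm$ are $B_\infty\Sigma(\theta)$ and $-B_\infty\Sigma(\theta+\pi)$. They coincide, so the equation holds weakly across $\{x_1=0\}$. Finally, $u$ is continuous for $x_1\ne0$ and $u(x_1,0)=F(0)\operatorname{sign}x_1$. Hence no representative of $u$ is continuous at the origin.

\subsection{The Case $1<p<2$}

Here $N=1$. We look for a function $u$, increasing in $v$, and a scalar flux $b$ with
\begin{equation}\label{goal}
Yu=b_v,\qquad b\asymp u_v^{p-1}.
\end{equation}
Put $\alpha:=\frac1{p+1}$, $\beta:=1+\frac1p$ and $a:=\frac p{2-p}>1$. Note that $\alpha\beta=1/p$ and $2\alpha-1=\alpha(1-p)$.

\subsubsection{An auxiliary profile}

We claim that there is a positive Lipschitz function $\Upsilon$ on $\R$ such that $L:=(\Upsilon+\beta s)\Upsilon'-\Upsilon/p$ is even and
\begin{equation}\label{ups}
\Upsilon-s\Upsilon'\asymp\Upsilon\asymp(1+|s|)^\alpha,\qquad\Xi(s):=\int_0^1y^{a-2}L(ys)\,dy\asymp(1+|s|)^{2\alpha-1}.
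\end{equation}

For $s\leqslant-1$ take $\Upsilon=\epsilon(3|s|^\alpha-|s|^{2\alpha-1})$. Then
$$\Upsilon-s\Upsilon'=\epsilon(1-\alpha)\big(3|s|^\alpha-2|s|^{2\alpha-1}\big),\qquad L=\big(\epsilon+O(\epsilon^2)\big)|s|^{2\alpha-1}.$$
Fix $\epsilon>0$ so small that $L\asymp|s|^{2\alpha-1}$ and $L\leqslant1$ there.

For $-1\leqslant s\leqslant0$ take $\Upsilon=2\epsilon+K(1+s)$. Then $\Upsilon-s\Upsilon'=2\epsilon+K$, and $L/K^2\to1+s$ uniformly as $K\to\infty$.

For $s>0$ continue $\Upsilon$ as the solution of
$$(\Upsilon+\beta s)\Upsilon'=\Upsilon/p+L(-s),$$
which makes $L$ even. As $K\to\infty$, $\Upsilon/K$ converges in $C^1[0,1]$ to $\Upsilon_0=(1+2s-s^2)^{1/2}$, and $\Upsilon_0-s\Upsilon_0'=(1+s)/\Upsilon_0>0$. Fix $K$ so large that $\Upsilon\geqslant2$, $\Upsilon-s\Upsilon'>0$ and $\Xi>0$ on $[0,1]$.

For $s\geqslant1$ the solution is increasing, and
$$\frac{s\Upsilon'}{\Upsilon}=\frac{1/p+L/\Upsilon}{\beta+\Upsilon/s}\leqslant\frac{1/p+1/2}{\beta}=:\vartheta<1.$$
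So it is global and $\Upsilon=O(s^\vartheta)$. The same formula then gives $s\Upsilon'/\Upsilon=\alpha+O(s^{\vartheta-1}+s^{2\alpha-1})$. This proves the first part of \eqref{ups}. The second part follows from
$$\Xi(s)=s^{1-a}\Big(\Xi(1)+\int_1^sy^{a-2}L(y)\,dy\Big),\qquad s\geqslant1,$$
because $a-1=\frac{2(p-1)}{2-p}>1-2\alpha$.

\subsubsection{The solution for $t<0$}

For $t<0$ and $\lambda\geqslant1$ put
$$s:=\frac{x}{\lambda|t|^\beta},\qquad V(t,x,\lambda):=\lambda|t|^{1/p}\Upsilon(s),\qquad d(t,x):=\big(|t|^{3\beta}+|x|^3\big)^{\alpha/3}.$$
By \eqref{ups}, $V(t,x,1)\asymp d$ and $V_\lambda\asymp V/\lambda$. Also $V_t+VV_x=\lambda|t|^{1/p-1}L(s)$.

For $v\geqslant V(t,x,1)$, the equation $v=V(t,x,\lambda)$ defines a locally Lipschitz function $\lambda(z)\geqslant1$. In this region set
$$u^0:=1-\lambda^{-a},\qquad b^0:=a\int_\lambda^\infty(V_t+VV_x)(t,x,l)\,l^{-a-1}\,dl=a\,|t|^{1/p-1}\lambda^{1-a}\,\Xi(s).$$
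Since $\lambda_v=1/V_\lambda$ and $Y\lambda=-(V_t+VV_x)/V_\lambda$, we have $Yu^0=b^0_v$. By \eqref{ups} and the identity $p-a=-a(p-1)$,
$$u^0_v\asymp\lambda^{-a}/v,\qquad b^0\asymp\lambda^{1-a}(v/\lambda)^{1-p}\asymp(u_v^0)^{p-1}.$$

For $v\leqslant-V(t,-x,1)$ put $u^0(t,x,v):=-u^0(t,-x,-v)$ and $b^0(t,x,v):=b^0(t,-x,-v)$. In the gap between the two regions put $u^0:=0$ and $b^0:=a|t|^{1/p-1}\Xi(x/|t|^\beta)$. Because $\Xi$ is even, $b^0$ is continuous. Hence $Yu^0=b_v^0$ in all of $\{t<0\}$. On each set $\{|v|\leqslant Cd\}$ we have $b^0\asymp d^{1-p}$, and $u^0_v\asymp1/d$ outside the gap.

Thus \eqref{goal} fails only in the gap, where $u_v^0=0$. To correct this, let $\varphi:=\epsilon_1td^2$ and
$$U:=-\varphi_x,\qquad R:=(2\varphi_t-U^2)^{1/2}.$$
We have $\varphi_t\geqslant\epsilon_1d^2$ and $|U|\leqslant\gamma\epsilon_1d$, so $R\asymp d$ for a small fixed $\epsilon_1>0$. Both $U$ and $R$ are $C^1$ away from the origin and homogeneous of degree one under $(t,x)\mapsto(r^pt,r^{p+1}x)$.

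Let $H$ be the distribution function of a smooth, even, compactly supported probability density with variance $1$. Put $u^1:=H((v-U)/R)$. We take $H'$ positive on an interval so long that $u_v^1\asymp1/d$ in the gap. The substitution $v=U+Ry$ gives
$$\int_\R Yu^1\,dv=-\int_\R H'(y)\Big[(U+Ry)_t+\tfrac12\big((U+Ry)^2\big)_x\Big]dy=-U_t-\tfrac12(U^2+R^2)_x=0.$$
Hence $b^1:=\int_{-\infty}^vYu^1\,dv$ and $u_v^1$ are supported in a set $\{|v|\leqslant Cd\}$. By homogeneity, $|b^1|\leqslant\gamma d^{1-p}$ and $0\leqslant u_v^1\leqslant\gamma/d$. For small $\epsilon_2>0$, the pair
$$u:=u^0+\epsilon_2u^1,\qquad b:=b^0+\epsilon_2b^1$$
therefore satisfies \eqref{goal} in $\{t<0\}$.

The function $u$ is bounded, and $u_v\leqslant\gamma/d\leqslant\gamma|x|^{-\alpha}$ is locally in $L^p$ up to $t=0$. It is nonconstant and invariant under $(t,x,v)\mapsto(r^pt,r^{p+1}x,rv)$. So it has the same positive oscillation in every $Q_r$.

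\subsubsection{Continuation to $t>0$}

It remains to make the origin an interior point. By the equation, $u$ has a bounded weak trace $u_0$ at $t=0$. We continue $u$ by a solution of the kinetic $p$-Laplace equation with this initial value.

Let $D=(\R/2\mathbb Z)\times(-1,1)$, identified with the square $|x|,|v|<1$. By the theory of monotone operators \cite[Ch.~2]{Lio}, for each $\epsilon>0$ the problem
$$Yu^\epsilon=\big(|u^\epsilon_v|^{p-2}u_v^\epsilon\big)_v+\epsilon\Delta_{x,v}u^\epsilon,\qquad u^\epsilon(0)=u_0,$$
has a solution in $L^2(0,1;H^1_0(D))$. Testing with truncations and with $u^\epsilon$ gives
$$|u^\epsilon|\leqslant\|u_0\|_\infty,\qquad\tfrac12\|u^\epsilon(t)\|_2^2+\int_0^t\!\!\int_D|u_v^\epsilon|^p\leqslant\tfrac12\|u_0\|_2^2.$$
Let $u$ and $b$ be weak limits of $u^\epsilon$ and $|u_v^\epsilon|^{p-2}u_v^\epsilon$ along a sequence $\epsilon\to0$. Then $Yu=b_v$, and $u^\epsilon(t)\rightharpoonup u(t)$ for every $t$. As $t\to0$ we have $u(t)\rightharpoonup u_0$, and the convergence is strong because $\|u(t)\|_2\leqslant\|u_0\|_2$. Mollification in $(t,x)$, as in Lemma \ref{chain}, yields
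$$\tfrac12\|u(t)\|_2^2+\int_0^t\!\!\int_Db\,u_v=\tfrac12\|u_0\|_2^2\qquad\text{for a.e.\ }t.$$
Hence $\limsup\int_0^t\!\int_D|u_v^\epsilon|^p\leqslant\int_0^t\!\int_Db\,u_v$, and Minty's argument gives $b=|u_v|^{p-2}u_v$.

The solutions for $t<0$ and $t>0$ have the same trace, so together they form a bounded weak solution in $(-1,1)^3$. It is discontinuous at the origin. By Lemma \ref{matrix}, Theorem \ref{th2} is proved. \qed

\end{document}
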